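# Quantum limits on compact hyperbolic surfaces are at least half Liouville

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every semiclassical measure $\mu$ of Laplace eigenfunctions on a compact hyperbolic surface satisfies $\mu\ge \frac12 m$, where $m$ is Liouville measure. No arithmetic assumption is needed. For quasimodes of frequency $\lambda$ and width $\epsilon/\log\lambda$, a Liouville component persists for every $\epsilon<\pi$, and the constant $\pi$ is sharp.

## 1. Introduction

Let $M$ be a compact connected surface of curvature $-1$, let $m$ be the Liouville probability measure on $S^*M$, and put $P=\sqrt{(-\Delta-1/4)_+}$. We consider unit vectors $\psi=\psi_\lambda\in L^2(M)$, with $\lambda\to\infty$ along a sequence, such that
$$\|(P-\lambda)\psi\|\to0. \tag{1.1}$$
A *semiclassical measure* is a subsequential limit $\mu$ of $f\mapsto\langle \mathrm{Op}_{1/\lambda}(f)\psi,\psi\rangle$. It is a probability measure on $S^*M$ invariant under the geodesic flow. Its *Liouville weight*
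$$\mathfrak l(\mu)=\max\{c:\mu\ge c\,m\}$$
is the weight of $m$ in its ergodic decomposition. The quantum unique ergodicity (QUE) conjecture of Rudnick and Sarnak [RS] says that $\mathfrak l(\mu)=1$ for eigenfunctions.

### Previous results

Lindenstrauss [Li] proved QUE for Hecke eigenfunctions on compact congruence surfaces. On a general $M$ there are two main constraints on limits of eigenfunctions (see the survey [No]).

* Anantharaman [An] proved that $\mu$ has positive entropy, and Anantharaman–Nonnenmacher [AN] proved $h_{KS}(\mu)\ge\frac12$.
* Dyatlov–Jin [DJ] proved that $\mu$ has full support, using the fractal uncertainty principle of Bourgain–Dyatlov [BD].

These were extended to variable curvature in [Ri] and [DJN]. Recently Cohen and Dyatlov [CD], as part of work in progress, used the nonlinearity of hyperbolic geometry to improve on the volume bound in the underlying uncertainty principle.

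Neither full support nor an entropy bound below $1$ forces $\mathfrak l(\mu)>0$: there are fully supported Gibbs measures, singular to $m$, with entropy arbitrarily close to $1$. To my knowledge, there was no $M$ for which $\mathfrak l(\mu)>0$ was known for all sequences of eigenfunctions.

For modes spectrally supported in $|P-\lambda|\le\epsilon/\log\lambda$, Eswarathasan [Es] obtained positive entropy when $\epsilon<\epsilon_0\approx0.137$. In the other direction, for every $\epsilon>\pi$, Eswarathasan–Nonnenmacher [EN, Prop. 1.9] constructed quasimodes with $\|(P-\lambda)\psi\|\le\epsilon/\log\lambda$ that concentrate entirely on a closed geodesic.

### New results

**Theorem 1.** *Every semiclassical measure of eigenfunctions on $M$ satisfies $\mu\ge\frac12m$. The same holds if $\|(P-\lambda)\psi\|=o(1/\log\lambda)$.*

In particular, for every open $U\subset M$,
$$\liminf_{\lambda\to\infty}\int_U|\psi_\lambda|^2\ \ge\ \frac12\,\frac{\operatorname{vol}U}{\operatorname{vol}M}.$$
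The theorem contains both full support and the bound $h_{KS}\ge\frac12$. It also shows that $m$ is the only ergodic semiclassical measure of eigenfunctions. It does not prove QUE. The fraction $\frac12$ is the Lebesgue weight of the scarred cat map eigenstates in [FND].

Under the hypothesis of Theorem 1, $e^{-i(\log\lambda)P}\psi$ equals $\psi$ up to a phase and $o(1)$. So Theorem 1 follows from the next statement.

**Theorem 2.** *Assume (1.1). If $\psi$ and $e^{-i(\log\lambda)P}\psi$ have semiclassical measures $\mu$ and $\mu'$ along the same sequence, then $\mathfrak l(\mu)+\mathfrak l(\mu')\ge1$.*

**Theorem 3.** *Suppose $\|(P-\lambda)\psi\|\le(\epsilon+o(1))/\log\lambda$.*

1. *If $\epsilon\le\pi/2$, then $\mathfrak l(\mu)\ge(1-\sin\epsilon)/2$.*
2. *If $\epsilon<\pi$, then $\mathfrak l(\mu)\ge c(\epsilon)>0$, with $c(\epsilon)$ independent of $M$.*

By [EN], $\pi$ is therefore the exact threshold in width for positive entropy, for full support, and for a Liouville component.

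### Method

At time separation $\log\lambda$, the stable horocycle coordinate at the first time and the unstable one at the second are Fourier dual. Section 2 encodes this in a limiting object.

Suppose the state is non-Liouville at both times. Large deviations then give an operator carrying one wave packet decomposition of the state to another, whose kernel has rows and columns of squared norm $O(e^{-cL})$ (Section 4). Necessarily $c\le1$. We reach a contradiction by showing that $c$ can always be replaced by $3c/2$. The gain comes from a fourth moment estimate averaged along the flow direction (Section 6). An entropy argument shows that the state avoids the exceptional set for this average (Sections 3 and 5).

Several ideas come from earlier work. The time scale is that of [AN, DJ], and the lift to the group is Zelditch's [Ze]. Fourth moments enter uncertainty principles in [DZ, CD], and the expectation that generic dilations improve such principles appears in [Dy]. Section 3 draws on the treatment of neutral directions in [LY], the use of noncommuting foliations in [EK], and multiscale entropy as in [Ho], with Gaussian smoothing as in [Kit].

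## 2. Reduction to a rigidity theorem

### 2.1. Quantum joinings

Passing to the orientation cover, assume $S^*M=\mathcal X=\Gamma\backslash G$ with $G=\mathrm{PSL}_2(\mathbb R)$. Normalize the volume of $M$ to be $1$. Put
$$a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad n_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad \bar n_r=\begin{pmatrix}1&0\\r&1\end{pmatrix}.$$
For $z=(x,y)\in\mathcal Z=\mathcal X\times\mathcal X$ and $w=(s,r)\in\mathbb R^2$, write
$$z+w=(xn_s,y\bar n_r),\quad za_t=(xa_t,ya_t),\quad w^t=(e^{-t}s,e^tr),\quad [w,w']=sr'-rs'.$$
Then $(z+w)a_t=za_t+w^t$.

A *covariant pair* on a Hilbert space $\mathcal H$ consists of a unital $*$-representation $f\mapsto M_f$ of $C(\mathcal Z)$ and strongly continuous unitaries $W(w)$ such that
$$W(w)W(w')=e^{i[w,w']/2}W(w+w'),\qquad W(w)M_fW(w)^*=M_{f(\cdot+w)}.$$
We extend $M_f$ to bounded Borel $f$ by the spectral theorem. On $L^2(\mathbb R)$ define
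$$W_0(s,r)\phi(q)=e^{-ir(q-s/2)}\phi(q-s),\qquad D_t\phi(q)=e^{-t/2}\phi(e^{-t}q),\qquad \phi_t=D_t(\pi^{-1/4}e^{-q^2/2}).$$

A *quantum joining* is a covariant pair together with a group of unitaries $A_t$ and an isometry $J:L^2(\mathbb R)\to\mathcal H$ satisfying
$$A_tM_fA_t^*=M_{f(\cdot\,a_t)},\quad A_tW(w^t)A_t^*=W(w),\quad W(w)J=JW_0(w),\quad A_tJ=JD_t.$$
Set $u_t=J\phi_t$. Define probability measures on $\mathcal Z$ by $\int f\,d\nu_t=\langle M_fu_t,u_t\rangle$, and put $\nu=\nu_0$. Then
$$z\sim\nu_t\ \Longrightarrow\ za_t\sim\nu. \tag{2.1}$$

For $t<t'$, take independent $z\sim\nu_t$, $z'\sim\nu_{t'}$, and centered Gaussians $s,r$ of variances $(e^{2t'}-e^{2t})/2$ and $(e^{-2t}-e^{-2t'})/2$. Then
$$z+(s,0)\ \text{ and }\ z'+(0,r)\ \text{ have the same law.} \tag{2.2}$$
Indeed, the averaged projections onto $W_0(s,0)\phi_t$ and onto $W_0(0,r)\phi_{t'}$ have the same Wigner function, the centered Gaussian with variances $(e^{2t'}/2,e^{-2t}/2)$. They are therefore equal, and pairing them with $J^*M_fJ$ gives (2.2).

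Fix a countable, uniformly dense set of real smooth functions on $\mathcal X$ of $m$-mean zero. For $f$ in this set put
$$\mathcal N^\pm(f)=\Big\{x:\liminf_{L\to\infty}\frac1L\int_0^Lf(xa_{\pm t})\,dt>1\Big\},\qquad \mathcal N^\pm=\bigcup_f\mathcal N^\pm(f).$$
These sets are flow invariant. Also $\mathcal N^+(f)$ is $n_s$-invariant and $\mathcal N^-(f)$ is $\bar n_r$-invariant. By the ergodic theorem, every invariant probability measure satisfies
$$\mu(\mathcal N^\pm)=1-\mathfrak l(\mu). \tag{2.3}$$

**Theorem 4.** *Every quantum joining satisfies $\nu(\mathcal N^+\times\mathcal N^-)=0$.*

We prove this in Sections 3–6. First we deduce Theorem 2.

### 2.2. The microlocal lift

Changing $\psi$ by $o(1)$, assume it is a sum of eigenfunctions $\psi^\tau$ of $P$ with distinct eigenvalues $\tau=\lambda+o(1)$. Under right translation $\mathsf R$ on $L^2(\mathcal X)$, each $\psi^\tau$ generates a copy of the principal series representation on $L^2(\mathbb R)$,
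$$\pi_\tau(g)\phi(q)=|cq+d|^{-1+2i\tau}\phi\Big(\frac{aq+b}{cq+d}\Big),\qquad g^{-1}=\begin{pmatrix}a&b\\c&d\end{pmatrix}.$$
The functions $e_n^\tau=\pi^{-1/2}(1+q^2)^{-1/2+i\tau}e^{2in\arctan q}$ form an orthonormal basis. They have eigenvalue $in$ for the rotation generator $\frac12(1+q^2)\partial_q+(\frac12-i\tau)q$.

Let $E_{\psi^\tau}$ be the intertwiner sending $e_0^\tau$ to $\psi^\tau$. Then $E_\psi=\sum_\tau E_{\psi^\tau}$ is an isometry from $L^2(\mathbb R)$ into $L^2(\mathcal X)$, and
$$\mathsf R(a_t)E_\psi=E_{e^{itP}\psi}D_t. \tag{2.4}$$

**Lemma 2.1.** *Suppose $\psi$ has semiclassical measure $\mu$, and $f\in C^\infty(\mathcal X)$ has finitely many Fourier modes along the fibres. Uniformly in $t\ge0$,*
$$\int f\,|E_\psi\phi_{-t}|^2dm=\int f\,d\mu+O_f(e^{-t}+e^t/\lambda)+o(1).$$

*Proof.* Put $\psi_n=\sum_\tau E_{\psi^\tau}e_n^\tau$ and $f_{jk}=\langle f\psi_j,\psi_k\rangle$. Then $f_{jk}=0$ unless $j-k=O_f(1)$. Let
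$$V_0=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad V_1=\tfrac12\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad V_\pm=V_0\mp iV_1.$$
Direct calculation gives $V_\pm e^\tau_n=(i\tau-\frac12\mp n)e^\tau_{n\pm1}$. Integrating by parts in $\langle fV_+\psi_j,\psi_{k+1}\rangle$ yields
$$(i\lambda-j)f_{j+1,k+1}=(i\lambda-k)f_{jk}+O(1).$$
Hence $f_{jk}=f_{j-k,0}+O(|k|/\lambda)$.

For fixed $n\ge0$ we have $\psi_{\pm n}=(V_\pm/i\lambda)^n\psi+o(1)$. Here $V_0,V_1$ are the horizontal unit vector fields along and across the flow. Thus, for $n\in\mathbb Z$, the number $f_{n0}$ is up to $o(1)$ the matrix element in $\psi$ of a semiclassical differential operator whose principal symbol on $S^*M$ is the weight $-n$ component of $f$. This gives Zelditch's formula $\sum_nf_{n0}\to\int f\,d\mu$.

Write $\phi_{-t}=\sum\beta_ne_n^\lambda$. Since $\sum\beta_ne_n^\tau=(1+q^2)^{i(\tau-\lambda)}\phi_{-t}$, we have $E_\psi\phi_{-t}=\sum\beta_n\psi_n+o(1)$. Applying the rotation generator and multiplication by $e^{2i\arctan q}-1$ to $\phi_{-t}$ gives
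$$\|(n\beta_n)\|_{\ell^2}\lesssim\lambda e^{-t}+e^t,\qquad \|(\beta_{n+1}-\beta_n)\|_{\ell^2}\lesssim e^{-t}.$$
Therefore $\sum\beta_j\bar\beta_kf_{jk}=\sum_nf_{n0}+O(e^{-t}+e^t/\lambda)$. ∎

### 2.3. Theorem 4 implies Theorem 2

Put $T=\log(2\lambda)$ and $\varepsilon=e^{-T/2}$, and define
$$J_\lambda=E_{e^{-iTP/2}\psi}\,D_{-T/2},\qquad \iota(g)=(ga_{-T/2},ga_{T/2})\in\mathcal Z\quad(g\in\mathcal X).$$
By separability, along a subsequence the limits
$$\langle f\otimes\phi,f'\otimes\phi'\rangle=\lim\int (f\bar f')\circ\iota\ \,J_\lambda\phi\ \overline{J_\lambda\phi'}\,dm$$
exist for all $f,f'\in C(\mathcal Z)$ and $\phi,\phi'\in L^2(\mathbb R)$. They define a positive semidefinite form. Let $\mathcal H$ be the associated Hilbert space. Let $M_f$ act on the first factor, and set
$$J\phi=1\otimes\phi,\quad W(w)(f\otimes\phi)=f(\cdot+w)\otimes W_0(w)\phi,\quad A_t(f\otimes\phi)=f(\cdot\,a_t)\otimes D_t\phi.$$

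We check that $W$ and $A_t$ preserve the form. For fixed $s,r,t$, uniformly in $g$,
$$\iota(gn_{\varepsilon s})=\iota(g)+(s,0)+o(1),\quad \iota(g\bar n_{\varepsilon r})=\iota(g)+(0,r)+o(1),\quad \iota(ga_t)=\iota(g)a_t.$$
Since $|1-\varepsilon^2rq|^{2i\tau}\to e^{-irq}$, the formula for $\pi_\tau$ gives, for fixed $\phi$ and with errors $o(1)$ in $L^2$,
$$\mathsf R(n_{\varepsilon s})J_\lambda\phi= J_\lambda W_0(s,0)\phi,\quad \mathsf R(\bar n_{\varepsilon r})J_\lambda\phi\approx J_\lambda W_0(0,r)\phi,\quad \mathsf R(a_t)J_\lambda\phi\approx e^{i\lambda t}J_\lambda D_t\phi.$$
Invariance of the form now follows from unitarity of $\mathsf R$. The algebraic relations and strong continuity are immediate, so we have a quantum joining.

By (2.4), the first marginal of $\nu_{-t}$ is the limit of $|E_\psi\phi_{-t}|^2m$. The second marginal of $\nu_t$ is the limit of $|E_{e^{-iTP}\psi}\phi_{t-T}|^2m$. By Lemma 2.1, these tend to $\mu$ and $\mu'$ as $t\to\infty$.

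It follows from (2.2) that the first marginal of $\nu$ is a Gaussian average of the $n_s$-translates of $\mu$. Likewise, the second is a Gaussian average of the $\bar n_r$-translates of $\mu'$. By (2.3),
$$\nu(\mathcal N^+\times\mathcal X)=1-\mathfrak l(\mu),\qquad \nu(\mathcal X\times\mathcal N^-)=1-\mathfrak l(\mu').$$
By Theorem 4 these numbers have sum at most $1$. ∎

## 3. Positive relative entropy forces spreading along the flow

This section is purely classical. Call a family $F_L:\mathcal Z\to[0,1]$, $L\to\infty$, *thin* if for some $C,\beta>0$,
$$\operatorname{Lip}F_L=O(e^{CL}),\qquad \sup_{x,y}\int_0^1F_L(xa_u,y)\,du=O(e^{-\beta L}).$$
Write $F^R(z)=\int_{[-R,R]^2}F(z+w)\,dw$.

Fix $\ell\ge1$. Constants in this section may depend on it. Let $\mathcal D\subset G$ be the exact fundamental domain lying over a Dirichlet polygon with suitable edges and vertices removed. For $z=(x,y)$, let $\tilde x_j\in\mathcal D$ represent $xa_{j\ell}$, and define $c_j\in\Gamma$ by $\tilde x_ja_\ell=c_j\tilde x_{j+1}$. The letters $c_j$ lie in a finite alphabet.

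Let $v_j\in\mathbb R^2/\pm1$ be the first column of $\tilde x_j$, let $\alpha_j=\log|v_j|$, and let $\xi$ be the direction of $v_0$. The $\alpha_j$ are bounded, and
$$v_{-n}=B_nv_0,\qquad B_n:=e^{-n\ell/2}c_{-n}\cdots c_{-1}=\tilde x_{-n}\operatorname{diag}(1,e^{-n\ell})\,\tilde x_0^{-1}. \tag{3.1}$$
In particular the matrices $B_n$ are uniformly bounded. We use two geometric facts.

* **(G1)** The word $c_{[0,n)}$ determines $\xi$ to within $O(e^{-n\ell})$.
* **(G2)** If $\xi$ is known to within $e^{-(k+K)\ell}$, with $k\ge0$, there are $O(K^{10})$ possibilities for $c_{[k,k+K)}$.

To see these, note that for $g,g'\in\mathcal D$ the lower left entry of $g^{-1}g'$ is comparable to the angle between their first columns. So for $t\ge0$, the points $ga_t$ and $g'a_t$ are at bounded distance exactly when this angle is $O(e^{-t})$. This proves (G1). It also shows that only $O(K)$ tiles are relevant in (G2). The word is then determined by the signs of $O(K)$ quadratic forms in the entries of $\tilde x_0$. These are linear forms on $\mathbb R^{10}$, and have $O(K^{10})$ sign patterns.

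Write $H$ for entropy and $I$ for mutual information. For a probability measure $\mathbb P$ invariant under $z\mapsto za_\ell$, define the relative entropy
$$\delta(\mathbb P)=\lim_{n\to\infty}\tfrac1nH(c_{[0,n)}\mid y).$$

**Proposition 3.1.** *If $\mathbb P$ is ergodic and $\delta=\delta(\mathbb P)>0$, then $\int F_L^R\,d\mathbb P\to0$ for every thin family and every $R$.*

*Proof.* Put $\rho=e^{-n\ell}$, and let $[\,\cdot\,]$ denote rounding to $\rho\mathbb Z$. Write $\omega=c_{[-n,0)}$ and $\omega^+=c_{[0,n)}$. The main claim is
$$\Theta_n:=H([\alpha_0]\mid y,\omega^+)\ \ge\ n\ell-o(n). \tag{3.2}$$

*Step 1: approximate independence.* Let $\mathcal G$ be generated by $y,v_0,c_0,c_1,\dots$, and put $\delta'=H(c_{-1}\mid\mathcal G)$. By (3.1) and the chain rule, $H(\omega\mid\mathcal G)=n\delta'$. Hence $\delta'\le\delta$.

Conversely, fix $\eta>0$. Approximating conditional probabilities in $L^1$, we find $k$ and a strictly positive probability vector $p(\cdot\mid y,c_{[0,k)},v)$, continuous in $(y,v)$, with
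$$-\mathbb E\log p(c_{-1}\mid y,c_{[0,k)},v_0)\le\delta'+\eta.$$
Round $v_0$ to a point $v^\circ$ of a fixed, sufficiently fine finite net. By (3.1), $B_jv^\circ$ is uniformly close to $v_{-j}$ for all $j\ge0$. Given $y,v^\circ,c_{[0,k)}$, the product
$$\prod_{j=0}^{n-1}p(c_{-j-1}\mid ya_{-j\ell},c_{[-j,-j+k)},B_jv^\circ)$$
is a probability distribution on words $\omega$. Gibbs' inequality gives $H(\omega\mid y)\le n(\delta'+2\eta)+O(1)$. Thus $\delta'=\delta$ and $I(\omega;\mathcal G\mid y)=o(n)$.

*Step 2: two pasts.* Let $x'$ be a conditionally independent copy of $x$ given $\mathcal G$, and use primes for its data. Then $\tilde x_0'=\tilde x_0n_s$ with $s$ bounded. Moreover $s\ne0$ almost surely, because by the ergodic theorem the conditional probability of $\omega$ given $\mathcal G$ is $e^{-n\delta+o(n)}$.

Let $\mathcal B$ be generated by $y,\omega,\omega'$. Conditional independence gives
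$$I(\omega,\omega';\mathcal G\mid y)\le2I(\omega;\mathcal G\mid y)=o(n). \tag{3.3}$$
Put $Y=\alpha_{-n}$. By (G1) and (3.1), the words $\omega,\omega^+$ determine $Y-\alpha_0$ to within $O(\rho)$. The same holds for the primed copy. So we can choose $Y'=\alpha'_{-n}+O(\rho)$ such that $Y'-Y$ is a function of $(\omega,\omega',\omega^+)$.

Stationarity gives $H([Y]\mid\mathcal B)\le H([Y]\mid y,\omega)=\Theta_n$. On the other hand, (3.3) gives
$$H([Y]\mid\mathcal B,\omega^+)=H([\alpha_0]\mid\mathcal B,\omega^+)+O(1)\ge\Theta_n-o(n).$$
Both estimates hold for $Y'$ up to $O(1)$. Therefore
$$I([Y];\omega^+\mid\mathcal B)+I([Y'];\omega^+\mid\mathcal B)=o(n),\qquad H([Y']\mid\mathcal B)\le\Theta_n+O(1). \tag{3.4}$$

*Step 3: Gaussian smoothing.* Let $N$ be an independent standard Gaussian, and let $h$ denote differential entropy. For a conditioning $\mathcal C$ on the original variables, de Bruijn's identity [CT, §17.7] reads
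$$\frac{d}{d\log\sigma}h(Y+\sigma N\mid\mathcal C)=\big\|\mathbb E[N\mid\mathcal C,Y+\sigma N]\big\|_2^2.$$
Since $Y$ is bounded, it follows that
$$\begin{aligned}H([Y]\mid\mathcal C)&=h(Y+\rho N\mid\mathcal C)+n\ell+O(1)\\&=\int_0^{n\ell}\Big(1-\big\|\mathbb E[N\mid\mathcal C,Y+e^{-t}N]\big\|_2^2\Big)dt+O(1).\end{aligned} \tag{3.5}$$
The same holds for $Y'$.

Now take $t$ independent and uniform in $[0,n\ell]$, include it in every conditioning, and put $\sigma=e^{-t}$. Define
$$\Xi=\mathbb E[N\mid\mathcal B,Y+\sigma N],\qquad \Xi'=\mathbb E[N\mid\mathcal B,Y'+\sigma N].$$
Adjoining $\omega^+$ to either conditioning gives the same $\sigma$-algebra. By (3.4), (3.5) and Pythagoras, both variables are $o(1)$-close in $L^2$ to the conditional expectation of $N$ on that algebra. Hence
$$\|\Xi-\Xi'\|_2\to0. \tag{3.6}$$

*Step 4: resampling.* Fix $\eta\in(0,1)$. Put $k=\lfloor t/\ell\rfloor+K_0$ with $K_0$ large, and let $\mathcal F$ be generated by $\mathcal B$, $Y+\sigma N$ and $c_{[0,k)}$. Use hats for a conditionally independent copy of all variables given $\mathcal F$. Set
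$$\vartheta=\big((\hat Y'-\hat Y)-(Y'-Y)\big)/\sigma.$$
We claim that for suitable $K_0$ and $\kappa>0$, and all large $n$,
$$\Pr(\kappa\le|\vartheta|\le\eta)\ge1-\eta. \tag{3.7}$$

By (G1), $\hat\xi$ is the direction of $v=\tilde x_0(1,b)^{\mathsf T}$, where $|b|\asymp|\hat\xi-\xi|\lesssim e^{-K_0\ell}\sigma$. Formula (3.1) gives
$$B_nv=\tilde x_{-n}(1,\rho b)^{\mathsf T},\qquad B_n'v=\tilde x'_{-n}(1-sb,\rho b)^{\mathsf T}.$$
The matrices $B_n,B_n'$ are unchanged by resampling, so
$$\sigma\vartheta=\log|1-sb|+O(\rho).$$
Now $\rho/\sigma\to0$ in probability, and $s$ is bounded and almost surely nonzero, with law independent of $n$. Thus it suffices to show that the probability $p$ of the event $|\hat\xi-\xi|\le e^{-(k+K)\ell}$ is small when $K$, and then $n$, are large.

By (3.3)–(3.5), $H(\omega^+\mid\mathcal B,Y+\rho N)\ge n\delta-o(n)$. Increasing the noise from $\rho$ to $\sigma$ can only increase conditional entropy. The chain rule, averaged over $k$, therefore gives
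$$H(c_{[k,k+K)}\mid\mathcal F,\hat\xi)=H(c_{[k,k+K)}\mid\mathcal F)\ge K\delta-o(1)\qquad(n\to\infty).$$
By the relative Shannon–McMillan theorem, with probability tending to $1$ as $K\to\infty$ this block lies in a $y$-measurable list of $e^{K\delta+o(K)}$ words. On our event it lies, by (G2), in a $\hat\xi$-measurable list of $O(K^{10})$ words. So the same entropy is at most $(1-p)K\delta+o(K)$, uniformly in $n$. Since $\delta>0$, this makes $p$ small and proves (3.7).

*Step 5: proof of (3.2).* Put $w=Y'/\sigma+N$ and write $\Xi'=g(w)$, where the function $g$ depends on $\mathcal B$ and $t$. Bayes' formula gives
$$g(w+a)=a-\partial_a\log\mathbb E[e^{-aN}\mid\mathcal B,w].$$
Consequently
$$g'(w)=1-\operatorname{Var}(N\mid\mathcal B,w)\le1,\qquad \mathbb E\,g'(w)=\|\Xi'\|_2^2.$$
Also
$$\sup_{|a|\le1}|g''(w+a)|\le8\,\mathbb E[|N|^3e^{|N|}\mid\mathcal B,w]\ \mathbb E[e^{|N|}\mid\mathcal B,w],$$
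and the right side has expectation bounded by an absolute constant.

We have $\hat\Xi=\Xi$ and $\hat w=w+\vartheta$. Hence (3.6) gives $g(w+\vartheta)-g(w)\to0$ in $L^2$. On the event in (3.7), Taylor's formula gives
$$|g'(w)|\le\kappa^{-1}|g(w+\vartheta)-g(w)|+\eta\sup_{|a|\le1}|g''(w+a)|.$$
As $\eta$ is arbitrary, $g'(w)\to0$ in probability. Since $g'\le1$, it follows that $\|\Xi'\|_2\to0$. Now (3.5) for $Y'$ and (3.4) yield (3.2).

*Step 6: thin families.* Write $\tilde x_0=\mathsf k\,a_un_{s'}$ with $\mathsf k\in\mathrm{PSO}(2)$. Then $\mathsf k$ is determined by $\xi$, $u=2\alpha_0$, and $s'$ is bounded. For some $R'=R+O(1)$,
$$F_L^R(z)\le\Phi(\mathsf k,u,y):=F_L^{R'}(\Gamma\mathsf ka_u,y).$$
The function $\Phi$ is bounded and $O(e^{CL})$-Lipschitz. Its integral in $u$ over a bounded interval is $O(e^{-\beta L})$, because $a_un_s=n_{e^us}a_u$.

Take $n=\lceil(C+\beta)L/\ell\rceil$. By (G1), given $y$ and $\omega^+$, only $O(e^{-\beta L/2}/\rho)$ values of $[\alpha_0]$ are compatible with $\Phi>e^{-\beta L/2}$. Thus
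$$\Theta_n\le n\ell-\tfrac12\beta L\,\mathbb P(\Phi>e^{-\beta L/2})+O(1).$$
By (3.2), this probability tends to zero. ∎

## 4. Bridges

A *kernel* is a function $b\in C_c^\infty(\mathcal Z\times\mathbb R^2)$. In a covariant pair put
$$\mathrm{Op}(b)=\int M_{b(\cdot,w)}W(w)\,dw,$$
and let $\|b\|$ be the supremum of $\|\mathrm{Op}(b)\|$ over all covariant pairs. Operator products and adjoints correspond to
$$(bb')(z,w)=\int b(z,w_1)b'(z+w_1,w-w_1)e^{i[w_1,w]/2}dw_1,\qquad b^*(z,w)=\overline{b(z+w,-w)}.$$

Each $z\in\mathcal Z$ gives a covariant pair on $L^2(\mathbb R^2)$, with $M_f\phi(p)=f(z+p)\phi(p)$ and $W(w)\phi(p)=e^{i[p,w]/2}\phi(p+w)$. There $\mathrm{Op}(b)$ has integral kernel
$$K_b^z(p,p')=b(z+p,p'-p)\,e^{i[p,p']/2}. \tag{4.1}$$
Put $\mathcal R_b(z)=\int|b(z,w)|^2dw$. The squared norms of the rows and columns of (4.1) are values of $\mathcal R_b$ and $\mathcal R_{b^*}$. In particular,
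$$\mathcal R_{bb'}\le\|b'\|^2\,\mathcal R_b. \tag{4.2}$$
If $b$ is supported in $\mathcal Z\times Q$, then for bounded Borel $f$,
$$\|M_f\mathrm{Op}(b)\|^2\le\sup\mathcal R_b\cdot\sup_z\int_Q|f(z-w)|^2dw. \tag{4.3}$$
This follows by Cauchy–Schwarz from
$$|\langle M_f\mathrm{Op}(b)u,u'\rangle|\le\int_Q\|M_{f(\cdot-w)}u\|\,\|M_{b(\cdot,w)}^*u'\|\,dw.$$

**Definition.** In a quantum joining, a *bridge of exponent $c>0$* is a family of kernels $b_L$, defined for all large $L$, such that for some constants $C,C_k$:

* **(a)** $b_L$ is supported in $|s|\le CLe^L$, $|r|\le CL$.
* **(b)** $\|b_L\|_{C^k}\le C_ke^{C(k+1)L}$ for all $k$.
* **(c)** $\|b_L\|\le C$, and $\|\mathrm{Op}(b_L)u_0-u_L\|+\|\mathrm{Op}(b_L)^*u_L-u_0\|\to0$.
* **(d)** $\mathcal R_{b_L},\ \mathcal R_{b_L^*}\le Ce^{-cL}$.

By (4.3) with $f=1$, a bridge has $\|\mathrm{Op}(b_L)\|^2\lesssim L^2e^{(1-c)L}$. Together with (c), this shows that
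$$\text{every bridge has exponent }c\le1. \tag{4.4}$$

**Lemma 4.1.** *If $\nu(\mathcal N^+(f)\times\mathcal N^-(f'))=1$, then a bridge exists.*

*Proof.* Let $k_L(w)=(2\pi)^{-1}\langle\phi_L,W_0(w)\phi_0\rangle$. Moyal's identity gives $\int k_L(w)W_0(w)dw=\langle\cdot,\phi_0\rangle\phi_L$. By the Stone–von Neumann theorem, $\int k_LW$ has norm at most $1$ in every covariant pair. (See [Fo, Ch. 1] for both facts.) In our joining it sends $u_0$ to $u_L$, and its adjoint sends $u_L$ to $u_0$. A Gaussian integral gives
$$|k_L(s,r)|\lesssim e^{-L/2}\exp\big(-(e^{-2L}s^2+r^2)/4\big).$$
Smoothly truncating where $e^{-L}|s|\ge L$ or $|r|\ge L$ gives a kernel $\tilde k_L$ satisfying (a) and (b), with $\|k_L-\tilde k_L\|_1\to0$.

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Put $\chi_L(x)=\chi(\frac1L\int_0^Lf(xa_t)dt)$, and define $\chi'_L(y)$ in the same way from $f'$. The hypothesis and (2.1) give $\|(1-M_{\chi_L})u_0\|\to0$ and $\|(1-M_{\chi_L'})u_L\|\to0$. Hence
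$$b_L(z,w)=\chi'_L(y)\,\tilde k_L(w)\,\chi_L(xn_s)$$
satisfies (a)–(c). Moreover,
$$\mathcal R_{b_L}\lesssim\sup_x\int_0^1\chi_L(xn_sa_{-L})\,ds,\qquad \mathcal R_{b_L^*}\lesssim\sup_y\int_0^1\chi_L'(y\bar n_r)\,dr.$$

The large deviation theorem for Liouville measure [Kif] says that for smooth $f$ of mean zero,
$$m\Big\{x:\Big|\frac1L\int_0^Lf(xa_t)dt\Big|\ge\frac14\Big\}=O(e^{-cL})$$
for some $c>0$. Replacing $y\bar n_r$ by $y\bar n_ra_un_s$, with $u,s\in[0,1]$, changes forward averages by $O(1/L)$. The image of Lebesgue measure on $(r,u,s)\in[0,1]^3$ is at most a constant times $m$, uniformly in $y$. So the second supremum decays exponentially. The same argument in reversed time handles the first. This proves (d). ∎

## 5. Thin families are negligible

**Proposition 5.1.** *If a quantum joining has a bridge, then $\int F_L\,d\nu\to0$ for every thin family.*

*Proof.* We shadow $\nu$ by an invariant measure and apply Proposition 3.1. Fix $R\ge1$. We will choose $\ell$ large in terms of $R$.

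*Step 1: a Markov chain.* Take $z\sim\nu$ and an independent centered Gaussian $s$ of variance $(e^{2\ell}-1)/2$. Let $\kappa_\zeta$ be the conditional law of $s$ given $\zeta=z+(s,0)$.

Define a backward transition as follows. Given $z_{j+1}$, draw an independent centered Gaussian $r_j$ of variance $(1-e^{-2\ell})/2$, and set
$$\zeta_j=z_{j+1}a_{-\ell}+(0,r_j),\qquad s_j\sim\kappa_{\zeta_j},\qquad z_j=\zeta_j-(s_j,0).$$
By (2.1) and (2.2), this transition preserves $\nu$. Take the two-sided stationary chain, and let $\mathcal M_j$ be generated by all its variables of index at least $j$. Put
$$S_j=\sum_{k\ge1}e^{-k\ell}s_{j-k},\qquad S_j'=\sum_{k\ge0}e^{-k\ell}r_{j+k},\qquad z_j^*=z_j-(S_j,S_j').$$
Then $\mathbb E|S_j|,\mathbb E|S_j'|\le2$ and $z_{j+1}^*=z_j^*a_\ell$. So the law $\mathbb P$ of $z_0^*=(x^*,y^*)$ is $a_\ell$-invariant. Note that $y^*$ is $\mathcal M_j$-measurable for every $j$.

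*Step 2: the transitions are spread out.* Call $\zeta$ *bad* if $\kappa_\zeta$ gives mass greater than $1/100$ to some interval of length $2R+2$. Using rational centers, choose a measurable $s_*(\zeta)$ such that $\kappa_\zeta\{|s-s_*(\zeta)|\le R+2\}>1/100$ for bad $\zeta$. With $\varphi$ the density of $s$,
$$\Pr(\zeta\text{ bad})\le100\int\Phi\,d\nu,\qquad \Phi(z)=\int\varphi(s)\,\mathbf 1\{|s-s_*(z+(s,0))|\le R+2\}\,ds.$$
Substituting $t'=t+s$ gives
$$\int_0^{e^\ell}\Phi(z+(t,0))\,dt\le(2R+4)\int\sup_{t'-e^\ell\le s\le t'}\varphi(s)\,dt'=O(R),$$
uniformly in $\ell$ and $z$. So (4.3) yields $\|M_{\sqrt\Phi}\,\mathrm{Op}(b_\ell^*)\|^2\lesssim R\ell^2e^{-c\ell}$. Since $u_0=\mathrm{Op}(b_\ell^*)u_\ell+o(1)$ and $\Phi\le1$, we get $\int\Phi\,d\nu\to0$ as $\ell\to\infty$. Fix $\ell$ such that $\Pr(\zeta\text{ bad})\le1/R$.

*Step 3: positive relative entropy.* Let $\mathcal Z_0$ be the union of the ergodic components of $\mathbb P$ with $\delta=0$. We claim that
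$$\mathbb P(\mathcal Z_0)\le8/R. \tag{5.1}$$
Relative entropy is the average of its values on ergodic components. Hence there are $y^*$-measurable lists of $e^{o(n)}$ words that contain the word $c_{[0,n)}$ of $x^*$ on all of $\mathcal Z_0$ except a set of probability $o(1)$.

Let $g\in\mathcal D$ represent the first coordinate of $z_n$. Suppose $|S_n|\le R$, and let $\gamma$ be the product of the word. Then
$$\gamma\gamma'g\,n_{-S_n}a_{-n\ell}\in\mathcal D$$
for some $\gamma'$ in a finite subset of $\Gamma$ depending only on $R$. For given $\gamma,\gamma',g$, this confines $S_n$ to an interval of length $O(e^{-n\ell})$. We thus obtain an $\mathcal M_n$-measurable list of $e^{o(n)}$ guesses $\hat S_n$. If the word is listed and $|S_n|\le R$, one guess satisfies $|\hat S_n-S_n|\le e^{-n\ell}$.

For any guess, define $\hat S_j=e^\ell\hat S_{j+1}-s_j$ recursively. For the correct guess, $|\hat S_j-S_j|\le1$ whenever $0\le j<n$. The event
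$$\mathcal E_j=\{|\hat S_j|\le R+1\text{ and }\zeta_j\text{ is not bad}\}$$
lies in $\mathcal M_j$ and has conditional probability at most $1/100$ given $\mathcal M_{j+1}$. So the probability that at least half of the $\mathcal E_j$ occur for some guess is at most $e^{o(n)}2^n10^{-n}=o(1)$.

By Markov's inequality, outside probability $2(2/R+1/R)$, at least half of the indices have $|S_j|\le R$ and $\zeta_j$ not bad. For these indices, $\mathcal E_j$ holds for the correct guess. Adding $\Pr(|S_n|>R)\le2/R$ proves (5.1).

*Step 4: conclusion.* Given $\eta>0$, strong continuity of $W$ provides $\theta\in(0,1)$ such that
$$\Big|\int F(z+w)\,d\nu-\int F\,d\nu\Big|\le\eta$$
for all $w\in[0,\theta]^2$ and all Borel $F$ with $0\le F\le1$. Average over these $w$. Then discard the events $z_0^*\in\mathcal Z_0$, $|S_0|>R$ and $|S_0'|>R$. This gives
$$\int F_L\,d\nu\le\eta+\frac{12}R+\theta^{-2}\int_{\mathcal Z\setminus\mathcal Z_0}F_L^{R+1}\,d\mathbb P.$$
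The last integral tends to zero, by Proposition 3.1 on each ergodic component and dominated convergence. As $\eta$ and $R$ are arbitrary, the proposition follows. ∎

## 6. Amplification

**Proposition 6.1.** *A quantum joining with a bridge of exponent $c$ has a bridge of exponent $3c/2$.*

*Proof.* Let $d$ be a large integer, fixed below. Implied constants may depend on $d$. Define
$$b_{L,j}(z,w)=b_L\big(za_{(j-1)L},w^{(j-1)L}\big),\qquad q=b_{L,d}\cdots b_{L,1}.$$
Then $\mathrm{Op}(b_{L,j})=A_{(j-1)L}\mathrm{Op}(b_L)A_{(j-1)L}^*$. Each $b_{L,j}$ has the same norm as $b_L$ and satisfies (d). Thus $\|q\|=O(1)$, and
$$\mathrm{Op}(q)u_0=u_{dL}+o(1),\qquad \mathrm{Op}(q)^*u_{dL}=u_0+o(1). \tag{6.1}$$
Put $F=\mathcal R_{qq^*}$ and $F'=\mathcal R_{q^*q}$. We will prove that, for $d$ large enough,
$$\sup_{x,y}\int_0^1(F+F')(xa_u,y)\,du\lesssim e^{-7cdL/4}. \tag{6.2}$$

*Step 1: polygons.* We have $F(z)=K^z_{qq^*qq^*}(0,0)$. By (4.1), this is an integral over closed polygons in $\mathbb R^2$ with $4d$ edges. Each polygon consists of four paths
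$$o_1\to p_1\to o_2\to p_2\to o_1,\qquad o_1=0.$$
Each path has one vertex at each level $0,\dots,d$, with $o_1,o_2$ at level $d$ and $p_1,p_2$ at level $0$. An edge joining $v$ at level $j$ to $v'$ at level $j-1$ contributes $b_{L,j}(z+v,v'-v)$ or its conjugate. The remaining factor is $e^{i\mathcal A}$, where $\mathcal A=\oint s\,dr$ is the signed area.

By (a), such an edge has $|\Delta s|\lesssim Le^{jL}$ and $|\Delta r|\lesssim Le^{-(j-1)L}$. So the level $j$ vertex $v$ on a path between $o$ and $p$ satisfies
$$|s(v)-s(p)|\lesssim Le^{jL},\qquad |r(v)-r(o)|\lesssim Le^{-jL}. \tag{6.3}$$
Along the path from $o$ to $p$ we therefore have $\int s\,dr=s(p)(r(p)-r(o))+O(L^2e^L)$. Summing over the four paths,
$$\mathcal A=\mathsf s\,\mathsf r+O(L^2e^L),\qquad \mathsf s=s(p_1)-s(p_2),\quad \mathsf r=r(o_2)-r(o_1). \tag{6.4}$$
Also $|\mathsf s|\lesssim Le^{dL}$ and $|\mathsf r|\lesssim L$.

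*Step 2: averaging removes polygons of large area.* In the integral for $F(xa_u,y)$, replace every vertex $(s,r)$ by $(e^{-u}s,r)$. The phase becomes $e^{-u}\mathcal A$, and the Jacobian is $e^{-(4d-1)u}$. Since $a_un_{e^{-u}s}=n_sa_u$, each amplitude factor, as a function of $u$, has the form
$$b_L\big((x_1a_u,y_1),(e^{-u}s_1,r_1)\big)$$
or its conjugate, with $x_1,y_1,s_1,r_1$ independent of $u$. By (a) and (b), its $k$th derivative is $O_k(e^{C_1(k+1)L})$. Crucially, **the constant $C_1\ge1$ does not depend on $j$ or $d$.**

Integrate against a fixed smooth, compactly supported majorant of $\mathbf 1_{[0,1]}(u)$. If $|\mathcal A|\ge e^{(C_1+1)L}$, then $k$ integrations by parts bound the $u$-integral by $O_k(e^{4dC_1L-kL})$. The set of contributing polygons has volume $e^{O(dL)}$. Taking $k$ large, these polygons contribute $O(e^{-2cdL})$.

*Step 3: polygons of small area.* For the remaining polygons, undo the substitution and take absolute values. By (6.4), $|\mathsf s\mathsf r|\lesssim e^{(C_1+2)L}$. Let $j\in\{1,\dots,d-1\}$ be minimal with $|\mathsf s|\le e^{(j+2)L}$. Then $|\mathsf r|\lesssim e^{(C_1+1-j)L}$, by minimality if $j\ge2$ and by $|\mathsf r|\lesssim L$ if $j=1$.

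Let $v_{ab}$ be the level $j$ vertex between $o_a$ and $p_b$. By (6.3), the differences of these four vertices lie in a centered rectangle $Q_j$ of area
$$|Q_j|\lesssim e^{(C_1+3)L}.$$

Let $K^-(v,p)$ be the composition of the absolute values of the lowest $j$ integral kernels. Let $K^+(o,v)$ be the same for the highest $d-j$. As in (6.3), given the endpoints, each intermediate vertex lies in a rectangle of area $O(L^2)$. By Cauchy–Schwarz and (d), the rows and columns of $K^-$ and $K^+$ therefore have squared norms at most
$$\Lambda_-=L^{O(d)}e^{-cjL}\quad\text{and}\quad\Lambda_+=L^{O(d)}e^{-c(d-j)L},$$
respectively.

We must integrate $\prod_{a,b}K^+(o_a,v_{ab})K^-(v_{ab},p_b)$. By Cauchy–Schwarz, the integrals in $p_1,p_2,o_2$ give at most $\Lambda_-^2\Lambda_+$. The integrals in $v_{21},v_{22}$ then give $|Q_j|^2$. What remains is
$$\iint_{v_{11}-v_{12}\in Q_j}K^+(0,v_{11})K^+(0,v_{12})\,dv_{11}dv_{12}\le|Q_j|\Lambda_+.$$
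Summing over $j$, the total is at most $L^{O(d)}e^{(3C_1+9)L-2cdL}$.

Choose $d$ with $cd/4\ge3C_1+10$. This proves (6.2) for $F$. For $F'$ the polygon is pinned at $p_1=0$ instead of $o_1=0$. The same proof applies, with $K^+$ and $K^-$ exchanged in the final integrations.

*Step 4: the new bridge.* Put $L'=dL$. With $\chi$ as in Lemma 4.1, define
$$g=1-\chi(e^{3cL'/2}F),\qquad g'=1-\chi(e^{3cL'/2}F'),$$
$$\tilde b_{L'}(z,w)=g(z)\,(qq^*q)(z,w)\,g'(z+w).$$
Property (a) follows by adding supports. Property (b) follows from the chain rule, since only finitely many products, flows for time $O(L)$, and horocycle translations of size $e^{O(L)}$ are involved.

By (6.2), the families $1-g'$ and $(1-g)(\cdot\,a_{-L'})$ are thin. Proposition 5.1 and (2.1) give
$$M_{g'}u_0=u_0+o(1),\qquad M_gu_{L'}=u_{L'}+o(1).$$
Since $\mathrm{Op}(\tilde b_{L'})=M_g\mathrm{Op}(q)\mathrm{Op}(q)^*\mathrm{Op}(q)M_{g'}$, property (c) follows from (6.1). Finally, (4.2) gives
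$$\mathcal R_{\tilde b_{L'}}\lesssim g^2F\le e^{-3cL'/2},\qquad \mathcal R_{\tilde b_{L'}^*}\lesssim g'^2F'\le e^{-3cL'/2},$$
which is (d). ∎

**Proof of Theorem 4.** Suppose some $E=\mathcal N^+(f)\times\mathcal N^-(f')$ has $\nu(E)>0$. The set $E$ is invariant under the flow and under $\mathbb R^2$. Hence $M_{\mathbf 1_E}$ commutes with all $A_t$ and $W(w)$. As $W_0$ is irreducible, $J^*M_{\mathbf 1_E}J$ is the scalar $\nu(E)$.

Replacing $J$ by $\nu(E)^{-1/2}M_{\mathbf 1_E}J$ therefore gives a quantum joining with $\nu(E)=1$. By Lemma 4.1 it has a bridge. Finitely many applications of Proposition 6.1 give a bridge of exponent greater than $1$, contradicting (4.4). ∎

Theorems 1 and 2 are now proved.

## 7. Proof of Theorem 3

Take the Hilbert space ultraproduct of $L^2(M)$ along a sequence realizing $\mu$. Let $\mathcal K'$ consist of the classes $v=(v_\lambda)$ with
$$\lim\|\mathbf 1_{|P-\lambda|>\eta\lambda}v_\lambda\|=0\quad\text{for all }\eta>0.$$
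Define the closed subspace $\mathcal K\subset\mathcal K'$ in the same way, with $\eta$ in place of $\eta\lambda$. Its vectors have representatives with $\lim\|(P-\lambda)v_\lambda\|=0$. Both spaces are preserved by
$$U_t=\big(e^{-it(\log\lambda)(P-\lambda)}\big)_\lambda.$$

Semiclassical quantization gives a $*$-representation of $C(\mathcal X)$ on $\mathcal K'$, whose spectral measures $\mu_v$ are the semiclassical measures. Let $\Pi$ be its spectral projection onto $\mathcal N^+$, and put $\Pi_t=U_{-t}\Pi U_t$.

The projection $\Pi$ preserves $\mathcal K$. Indeed, for $v\in\mathcal K$, both $\mu_v$ and $\mathcal N^+$ are flow invariant. By time averaging, $\mathbf 1_{\mathcal N^+}$ is thus an $L^2(\mu_v)$-limit of smooth functions $f$ with $\|V_0f\|_\infty\to0$. For such $f$, the commutator formula gives
$$\lim\|(P-\lambda)\mathrm{Op}_{1/\lambda}(f)v_\lambda\|\le\|V_0f\|_\infty\|v\|.$$
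Chebyshev's inequality then gives $\Pi v\in\mathcal K$.

Apply Theorem 2 along subsequences realizing the ultralimits. With (2.3), it gives $\Pi_0+\Pi_1\le1$ on $\mathcal K$, and hence $\Pi_1\Pi_0=0$ there. By hypothesis, the curve $U_t\psi$ has speed at most $\epsilon$.

*Part 1.* Let $\theta_t=\arccos\|\Pi U_t\psi\|$, so that $\mathfrak l(\mu)=\sin^2\theta_0$. Orthogonality gives $\theta_0+\theta_1\ge\pi/2$, and the speed bound gives $\theta_1\le\theta_0+\epsilon$. Therefore
$$\mathfrak l(\mu)\ge\sin^2\Big(\frac\pi4-\frac\epsilon2\Big)=\frac{1-\sin\epsilon}2.$$

*Part 2.* Egorov's theorem up to the Ehrenfest time ([AN, §5]; see also [DJ]) implies that, for fixed $|t|<1$ and symbols $f,f'\in C_c^\infty(T^*M\setminus0)$,
$$\big\|\big[e^{it(\log\lambda)P}\mathrm{Op}_{1/\lambda}(f)e^{-it(\log\lambda)P},\ \mathrm{Op}_{1/\lambda}(f')\big]\big\|\to0.$$
Thus $\Pi_t$ and $\Pi_{t'}$ commute when $|t-t'|<1$. On $\mathcal K$, the contraction $Q=\Pi U_{1/n}\Pi$ consequently satisfies
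$$Q^n=U_1\Pi_1\Pi_{1-1/n}\cdots\Pi_{1/n}\Pi_0=0.$$
The Haagerup–de la Harpe inequality [HH] states that a contraction with $Q^n=0$ satisfies $|\langle Qv,v\rangle|\le\cos\frac{\pi}{n+1}\,\|v\|^2$. Applying it to $v=\Pi\psi$ gives
$$2\sin\frac{\pi}{2n+2}\,\sqrt{1-\mathfrak l(\mu)}\ \le\ \|(U_{1/n}-1)\Pi\psi\|\ \le\ \frac\epsilon n+2\sqrt{\mathfrak l(\mu)}.$$
If $\epsilon<\pi$, choose $n$ with $2n\sin\frac\pi{2n+2}>\epsilon$. This gives a positive lower bound on $\mathfrak l(\mu)$ depending only on $\epsilon$. ∎

## References

[An] N. Anantharaman, *Entropy and the localization of eigenfunctions*, Ann. of Math. 168 (2008).

[AN] N. Anantharaman, S. Nonnenmacher, *Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold*, Ann. Inst. Fourier 57 (2007).

[BD] J. Bourgain, S. Dyatlov, *Spectral gaps without the pressure condition*, Ann. of Math. 187 (2018).

[CD] A. Cohen, S. Dyatlov, *Nonlinear uncertainty principle*, arXiv:2610.37549.

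[CT] T. Cover, J. Thomas, *Elements of Information Theory*, 2nd ed., Wiley, 2006.

[Dy] S. Dyatlov, *An introduction to fractal uncertainty principle*, J. Math. Phys. 60 (2019).

[DJ] S. Dyatlov, L. Jin, *Semiclassical measures on hyperbolic surfaces have full support*, Acta Math. 220 (2018).

[DJN] S. Dyatlov, L. Jin, S. Nonnenmacher, *Control of eigenfunctions on surfaces of variable curvature*, J. Amer. Math. Soc. 35 (2022).

[DZ] S. Dyatlov, J. Zahl, *Spectral gaps, additive energy, and a fractal uncertainty principle*, Geom. Funct. Anal. 26 (2016).

[EK] M. Einsiedler, A. Katok, *Invariant measures on $G/\Gamma$ for split simple Lie groups*, Comm. Pure Appl. Math. 56 (2003).

[Es] S. Eswarathasan, *Entropy of logarithmic modes*, arXiv:2102.13528.

[EN] S. Eswarathasan, S. Nonnenmacher, *Strong scarring of logarithmic quasimodes*, Ann. Inst. Fourier 67 (2017).

[FND] F. Faure, S. Nonnenmacher, S. De Bièvre, *Scarred eigenstates for quantum cat maps of minimal periods*, Comm. Math. Phys. 239 (2003).

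[Fo] G. Folland, *Harmonic Analysis in Phase Space*, Princeton, 1989.

[HH] U. Haagerup, P. de la Harpe, *The numerical radius of a nilpotent operator on a Hilbert space*, Proc. Amer. Math. Soc. 115 (1992).

[Ho] M. Hochman, *On self-similar sets with overlaps and inverse theorems for entropy*, Ann. of Math. 180 (2014).

[Kif] Y. Kifer, *Large deviations in dynamical systems and stochastic processes*, Trans. Amer. Math. Soc. 321 (1990).

[Kit] S. Kittle, *Absolutely continuous self-similar measures with exponential separation*, Ann. Sci. Éc. Norm. Supér. 57 (2024).

[LY] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms I*, Ann. of Math. 122 (1985).

[Li] E. Lindenstrauss, *Invariant measures and arithmetic quantum unique ergodicity*, Ann. of Math. 163 (2006).

[No] S. Nonnenmacher, *Quantum ergodicity and semiclassical measures: mathematical results*, arXiv:2606.12098.

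[Ri] G. Rivière, *Entropy of semiclassical measures in dimension 2*, Duke Math. J. 155 (2010).

[RS] Z. Rudnick, P. Sarnak, *The behaviour of eigenstates of arithmetic hyperbolic manifolds*, Comm. Math. Phys. 161 (1994).

[Ze] S. Zelditch, *Uniform distribution of eigenfunctions on compact hyperbolic surfaces*, Duke Math. J. 55 (1987).
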